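\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sP}{\mathsf P}

\begin{document}

\title{An operator-valued Kato square root theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Kato square root estimate, and the quadratic estimate for the associated perturbed Dirac operator, for bounded measurable coefficients whose values are operators on an infinite dimensional Hilbert space. Besides ellipticity, the only hypothesis is a logarithmic integral condition on the set of values, and this condition is optimal. As an application, we find the critical order of continuity for the square root problem on irrational quantum two-tori. The main ingredient is an operator-valued Carleson embedding theorem, obtained by counting the jumps of Dirichlet correctors on dyadic cubes.
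\end{abstract}

\maketitle

\section{Introduction}

Many estimates of Calder\'on-Zygmund theory deteriorate when scalar coefficients are replaced by $d\times d$ matrices. The basic example is the dyadic paraproduct, whose norm can be of order $\log d$ for a symbol bounded by one \cite{NPTV02,Mei06}. For this reason, operator-valued $T1$ theorems carry an extra hypothesis. Hyt\"onen and Weis \cite{HW06} ask $T1$ to take its values in a UMD space of operators. Hong, Liu and Mei \cite{HLM20}, with a view to singular integrals on quantum spaces, assume the symmetry $(T1)^*=T^*1$, under which the two paraproducts combine into a Haar multiplier. Recently Chen and Hong \cite{CH26} showed that Calder\'on's first commutator theorem fails for operator-valued symbols and on irrational quantum tori.

A principal achievement of the classical $T1$ and $Tb$ theory is the solution of Kato's square root problem,
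\begin{equation}\label{kato}
\dom\sqrt{L_A}=W^{1,2},\qquad \|\sqrt{L_A}\,u\|_2\simeq\|\nabla u\|_2,\qquad L_A=-\dv A\nabla,
\end{equation}
for bounded measurable accretive $A$ on $\R^n$. It was obtained in \cite{CMM82} for $n=1$, in \cite{AHLMT02} for all $n$, and in \cite{AHMT01} for finite systems; it was extended to perturbed Dirac operators in \cite{AKM06,AAM10}. The proofs for systems cover a space of matrices by finitely many cones, a step that has no counterpart in infinite dimensions. In fact, McIntosh's abstract counterexample \cite{Mc72} can be realized by an infinite system, see \cite[Section C.2]{Ban26}. The positive results known to us in infinite dimensions require H\"older continuous coefficients \cite{ER97}, or a form whose imaginary part is in a Schatten class on the whole form domain \cite{CK22}. We have found no result in the literature that covers even a rough coefficient with two noncommuting values.

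The purpose of this article is to prove \eqref{kato} for operator-valued coefficients under an optimal condition on their set of values. We assume no continuity, symmetry or commutation.

\bigskip

Let $H$ be a separable Hilbert space and $V=H\oplus H^n$. On $L_2(\R^n;V)$ consider the self-adjoint operator
$$D=\begin{pmatrix}0&\dv\\-\nabla&0\end{pmatrix},$$
and let $\mathcal R$ be the closure of its range. Let $B:\R^n\to\mathcal B(V)$ be measurable for the strong operator topology, and suppose that for some $0<\lambda\le1\le\Lambda$
\begin{equation}\label{ell}
\mathrm{Ellipticity\ condition:}\quad\|B(x)\|\le\Lambda,\qquad \operatorname{Re}\langle Bf,f\rangle\ge\lambda\|f\|_2^2\quad(f\in\mathcal R).
\end{equation}
Write $s_{r+1}(T)$ for the distance from an operator $T$ to the operators of rank at most $r$. The \emph{complexity} $\mathfrak c(B,\eps)$ is the least integer $r\ge1$ for which there is a set $\mathcal N$ of at most $2^r$ operators with
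$$\min_{N\in\mathcal N}s_{r+1}(B(x)-N)\le\eps\quad\text{for all }x.$$
Our hypothesis is that, for a nonincreasing function $r:(0,1)\to\{1,2,\dots\}$,
\begin{equation}\label{ent}
\mathrm{Complexity\ condition:}\quad\mathfrak c(B,\eps)\le r(\eps),\qquad\int_0^1\log r(\eps)\,d\eps<\infty.
\end{equation}

\begin{theorem}\label{thm:dirac}
Let $B$ satisfy \eqref{ell} and \eqref{ent}. Then
\begin{equation}\label{quad}
\int_0^\infty\|tBD(1+t^2(BD)^2)^{-1}f\|_2^2\,\frac{dt}t\le C\|f\|_2^2,\qquad f\in L_2(\R^n;V).
\end{equation}
Moreover,
\begin{itemize}
\item $BD$ has a bounded holomorphic functional calculus;
\item $\dom\sqrt{(BD)^2}=\dom D$ and $\|\sqrt{(BD)^2}\,u\|_2\simeq\|Du\|_2$.
\end{itemize}
The constants depend only on $n,\lambda,\Lambda$ and the function $r$.
\end{theorem}

For $B=\operatorname{diag}(1,A)$, the first diagonal entry of $(BD)^2$ is $L_A$. This gives the following.

\begin{corollary}\label{cor:kato}
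Let $A:\R^n\to\mathcal B(H^n)$ be bounded and strongly measurable, with $\operatorname{Re}\langle A\nabla u,\nabla u\rangle\ge\lambda\|\nabla u\|_2^2$ on $W^{1,2}(\R^n;H)$. If $A$ satisfies \eqref{ent}, then \eqref{kato} holds on $L_2(\R^n;H)$.
\end{corollary}

Condition \eqref{ent} is automatic when $\dim H<\infty$, so we obtain a new proof of the classical theorem. It also holds in the following cases, and it is preserved by sums.
\begin{itemize}
\item $A$ takes finitely many values. More generally, its range is covered by $N(\eps)\ge3$ norm balls of radius $\eps$, with $\int_0^1\log\log N(\eps)\,d\eps<\infty$.
\item $s_j(A(x))\le s_j$ for a decreasing sequence with $\sum_js_j/j<\infty$, which is Macaev's condition \cite{GK70}. This includes all bounded functions with values in a Schatten class $S_p$, $p<\infty$.
\end{itemize}
The integral in \eqref{ent} cannot be improved.

\begin{theorem}\label{thm:sharp}
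Let $n\ge1$, $H=\ell_2$, and let $r:(0,1)\to\{1,2,\dots\}$ be nonincreasing with $\int_0^1\log r(\eps)\,d\eps=\infty$. There is a continuous $A$ with $\|A(x)-I\|\le\frac12$ and $\mathfrak c(A,\eps)\le r(\eps)$ such that $W^{1,2}\not\subset\dom\sqrt{L_A}$.
\end{theorem}

\bigskip

We apply Corollary \ref{cor:kato} to the quantum torus $\mathbb T^n_\theta$. Let $\mathcal A_\theta$ be its $C^*$-algebra, and let $(U^k)_{k\in\mathbb Z^n}$ be the usual orthonormal basis of $L_2(\mathbb T_\theta^n)$. Put $\sP_\mu U^k=k_\mu U^k$ and $\varsigma_x(U^k)=e^{ik\cdot x}U^k$. A matrix $a\in M_n(\mathcal A_\theta)$ with $\operatorname{Re}a\ge\lambda>0$, acting by left multiplication, defines $L_a=\sum_{\mu,\nu}\sP_\mu a_{\mu\nu}\sP_\nu$ through its form on $W^{1,2}(\mathbb T^n_\theta)$. For $\alpha>0$ let
$$\|a\|_{(\alpha)}=\|a\|+\sup_{0<|x|\le1}\Big(\log\log\frac{e^e}{|x|}\Big)^{\alpha}\|\varsigma_x(a)-a\|.$$

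\begin{theorem}\label{thm:torus}
\emph{(i)} If $x\mapsto\varsigma_x(a)$ satisfies \eqref{ent}, in particular if $\|a\|_{(\alpha)}<\infty$ for some $\alpha>1$, then $\dom\sqrt{L_a}=W^{1,2}(\mathbb T^n_\theta)$ and $\|\sqrt{L_a}\,u\|_2\simeq\|\sP u\|_2$.

\emph{(ii)} Let $n=2$, let $\theta$ be irrational and let $0<\alpha<1$. There is $a$ with $\|a-1\|_{(\alpha)}<\frac14$ such that $W^{1,2}(\mathbb T^2_\theta)\not\subset\dom\sqrt{L_a}$.
\end{theorem}

Let us describe the proof of Theorem \ref{thm:dirac}. On each dyadic cube we solve the Dirichlet problem with affine data, as in quantitative homogenization \cite{AKuM19}. We expand these correctors in multilinear series, as in the early perturbative results \cite{CMM82,FJK85}, but use the series only to count how often the correctors jump in operator norm when a partition is refined. Between jumps, a local $Tb$ inequality holds with a small constant. A Rademacher-Menshov argument, related to Katz's bound for matrix paraproducts \cite{Kat97}, then gives an inequality for the Carleson embedding constant in which that constant can be absorbed. This last step is in the spirit of the extrapolation method of \cite{AHLT01}.

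Section 2 treats the dyadic model. Theorems \ref{thm:dirac}, \ref{thm:sharp} and \ref{thm:torus} are proved in Sections 3, 4 and 5 respectively. Constants never depend on $H$.

\section{The dyadic model: a Carleson embedding theorem}

In this section $B$ satisfies \eqref{ell}, and implicit constants depend only on $n,\lambda,\Lambda$ unless stated otherwise. Fix a system $\mathcal D$ of dyadic cubes. We write $\ch Q$ for the children of $Q$ and $\ch^sQ$ for its descendants of order $s$. The mean of $f$ on $R$ is $f_R$, and $\mathbb D_Rf$ is the martingale difference on $R$. A \emph{partition} is a finite partition of a dyadic cube into dyadic cubes, and $\sigma\preceq\tau$ means that $\tau$ refines $\sigma$. A family of cubes is \emph{$M$-Carleson} if its members inside any $Q\in\mathcal D$ have total volume at most $M|Q|$. For such a family, the scalar Carleson lemma gives $\sum_R|f_R|^2|R|\le4M\|f\|_2^2$.

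\bigskip

\noindent\textbf{Correctors.} Put $\mathcal R_Q=DW_0^{1,2}(Q;V)\subset\mathcal R$. Since the divergence has a bounded right inverse on cubes \cite{Bog79},
$$\mathcal R_Q=\{g\in L_2(Q;H):g_Q=0\}\oplus\nabla W^{1,2}_0(Q;H),$$
and each $g\in\mathcal R_Q$ can be written as
\begin{equation}\label{pot}
g=Dh,\qquad h\in W_0^{1,2}(Q;V),\qquad\|\nabla h\|_2+\ell(Q)^{-1}\|h\|_2\lesssim\|g\|_2.
\end{equation}
Let $\Gamma_Q$ be the orthogonal projection onto $\mathcal R_Q$, and let $\Gamma_\sigma=\sum_{P\in\sigma}\Gamma_P$. These projections decrease as $\sigma$ is refined. By the Lax-Milgram lemma, for $w\in V$ there is a unique function
$$\Phi^Qw\in w1_Q+\mathcal R_Q\quad\text{with}\quad\Gamma_QB\Phi^Qw=0,$$
and $\|\Phi^Qw\|_2\lesssim|Q|^{1/2}|w|$.

\bigskip

\noindent\textbf{Jumps.} Let $\Psi$ be a family of operators $\Psi^Q:V\to L_2(Q;V)$. Put $\Psi^\sigma=\sum_{P\in\sigma}\Psi^P$. If $Q$ is a union of cubes of $\sigma$, put
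$$\delta_\Psi(Q,\sigma)=|Q|^{-1/2}\|\Psi^Q-\Psi^\sigma\|_{V\to L_2(Q;V)}.$$
Define a seminorm by
$$\nu_m(\Psi)^2=\sup\frac1{m|Q_0|}\sum_{i=1}^m\sum_{Q\in\sigma_i}\delta_\Psi(Q,\tau_i)^2|Q|,$$
where the supremum is over all $Q_0\in\mathcal D$ and all partitions $\sigma_1\preceq\tau_1\preceq\sigma_2\preceq\dots\preceq\tau_m$ of $Q_0$. We write $\delta=\delta_\Phi$ and $m_l=2^{2^l}$.

\bigskip

\noindent\textbf{Distance to solutions.} A \emph{solution} in an open set $U$ is a function $v\in L_2(U;V)$ with $Dv$ locally in $L_2$ and $\langle BDv,D\varphi\rangle=0$ for $\varphi\in C_c^\infty(U;V)$. By mollification, any $\varphi\in\dom D$ with compact support in $U$ is admissible. Let $\eta\in C_c^\infty(U)$ be real and put $E=[D,\eta]$. Testing with $\eta^2v$ gives $\langle B(D(\eta v)-Ev),D(\eta v)+Ev\rangle=0$. Hence we have the Caccioppoli inequality
\begin{equation}\label{cacc}
\|D(\eta v)\|_2\lesssim\big\||\nabla\eta|v\big\|_2.
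\end{equation}
In particular, the solutions in the interior of a cube $R$ form a closed subspace $\mathcal H_R$ of $L_2(R;V)$.

For $w\in V$ choose an affine function $a_w$ with $Da_w=w$. Let $\beta_Rw$ be the orthogonal projection of $\ell(R)^{-1}a_w$ onto $\mathcal H_R^\perp$. This does not depend on the choice of $a_w$, since affine functions annihilated by $D$ are solutions. Thus $\beta_R$ is linear, and
$$\|\beta_Rw\|=\ell(R)^{-1}\operatorname{dist}(a_w,\mathcal H_R)\lesssim|R|^{1/2}|w|.$$

\begin{proposition}\label{prop:carl}
Suppose that there are numbers $\eps_l>0$ with
\begin{equation}\label{jump}
\mathrm{Jump\ condition:}\quad\nu_{m_l}(\Phi)\le\eps_l,\qquad\sum_{l\ge0}2^l\eps_l<\infty.
\end{equation}
Then $\sum_{R\in\mathcal D}\|\beta_Rf_R\|^2\le C\|f\|_2^2$ for all $f\in L_2(\R^n;V)$, where $C$ depends only on $n,\lambda,\Lambda$ and $(\eps_l)$.
\end{proposition}

We shall use the following form of Dorronsoro's estimate \cite{Dor85}. Let $A_Rh$ be the affine function with the same mean and the same mean gradient as $h$ on $R$. Put $\Omega_R(h)=\ell(R)^{-1}\|h-A_Rh\|_{L_2(R)}$. Then
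\begin{equation}\label{dor}
\sum_{R\in\mathcal D}\Omega_R(h)^2\lesssim\|\nabla h\|_2^2,\qquad h\in W^{1,2}(\R^n;V).
\end{equation}
Indeed, if $h$ has frequencies of size $2^k$, the sum over $\ell(R)=2^{-j}$ is $\lesssim2^{-|j-k|}\|\nabla h\|_2^2$. For $k\le j$ this follows by applying Poincar\'e's inequality twice. For $k>j$ it follows from the divergence theorem and the trace inequality, which give
$$\Omega_R(h)^2\lesssim\ell(R)^{-2}\|h\|^2_{L_2(R)}+\ell(R)^{-1}\|h\|_{L_2(R)}\|\nabla h\|_{L_2(R)}.$$
A Littlewood-Paley decomposition now yields \eqref{dor}.

\subsection{Two auxiliary results.}
The first is a local $Tb$ inequality with a constant controlled by jumps. For a partition $\sigma$ of $Q$, let $\mathcal S(Q,\sigma)$ be the set of dyadic cubes $R\subset Q$ that strictly contain a cube of $\sigma$. Put
\begin{align*}
\rho(P)&=\sum_{s\ge0}2^{-s}\Big(\frac1{|P|}\sum_{P'\in\ch^sP}\delta(P',\ch P')^2|P'|\Big)^{1/2},\\
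\mathfrak d(Q,\sigma)^2&=\delta(Q,\sigma)^2+\frac1{|Q|}\sum_{P\in\sigma}\rho(P)^2|P|.
\end{align*}

\begin{lemma}\label{lem:test}
For $w\in V$, the function $g=(\Phi^Q-\Phi^\sigma)w$ satisfies
$$\|g\|_2^2+\sum_{R\in\mathcal S(Q,\sigma)}\|\beta_R(w+g_R)\|^2\lesssim\mathfrak d(Q,\sigma)^2|Q||w|^2.$$
\end{lemma}

\begin{proof}
The bound for $\|g\|_2$ is the definition of $\delta$. As $g\in\mathcal R_Q$, we can write $g=Dh$ as in \eqref{pot}. For $P\in\sigma$ and $S\ge1$,
$$\Phi^Pw-w1_P=\sum_{s<S}\sum_{P'\in\ch^sP}(\Phi^{P'}-\Phi^{\ch P'})w+\sum_{P'\in\ch^SP}(\Phi^{P'}w-w1_{P'}).$$
Each summand belongs to the corresponding $\mathcal R_{P'}$, and we apply \eqref{pot} to it. The potential of the last sum has $L_2$-norm $O(2^{-S})$. Letting $S\to\infty$, we obtain $\phi_P\in\dom D$, supported in the closure of $P$, with
$$D\phi_P=\Phi^Pw-w1_P,\qquad\|\phi_P\|_2\lesssim\ell(P)\rho(P)|P|^{1/2}|w|.$$
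The function $v=a_w+h+\sum_P\phi_P$ satisfies $Dv=\Phi^Qw$ in $Q$. So it belongs to $\mathcal H_R$ for every $R\subset Q$. Since $D(a_w+A_Rh)=w+g_R$, for $R\in\mathcal S(Q,\sigma)$ we get
$$\|\beta_R(w+g_R)\|\le\Omega_R(h)+\ell(R)^{-1}\Big(\sum_{P\in\sigma,\,P\subset R}\|\phi_P\|_2^2\Big)^{1/2}.$$
Now sum the squares, using \eqref{dor} and $\sum_{R\supsetneq P}\ell(R)^{-2}\le\ell(P)^{-2}$.
\end{proof}

From now on, fix $Q_0\in\mathcal D$ and $J\ge1$, and work in the finite tree $\mathcal Q=\bigcup_{s\le J}\ch^sQ_0$. The cubes of $\ch^JQ_0$ are called \emph{bottom cubes}. Given families $\mathcal E_l\subset\mathcal Q$, put
$$\mathcal S_l(Q)=\{R\in\mathcal Q:\ R\subset Q,\text{ and no }P\in\mathcal E_l\text{ satisfies }R\subset P\subset Q\}.$$
The second result passes from constant vectors to arbitrary functions.

\begin{lemma}\label{lem:rm}
Let $\mathcal E_{l_0}\subset\mathcal E_{l_0+1}\subset\cdots$, where $\mathcal E_l$ is $M_l$-Carleson and $M_l\ge2$. Suppose that $\gamma_l\to0$ and that
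$$\sum_{R\in\mathcal S_l(Q)}\|\beta_Rw\|^2\le\gamma_l^2|Q||w|^2\qquad(Q\in\mathcal Q,\ w\in V,\ l\ge l_0).$$
Then, for $Q\in\mathcal Q$ and $f\in L_2(Q;V)$,
$$\Big(\sum_{R\in\mathcal S_{l_0}(Q)}\|\beta_Rf_R\|^2\Big)^{1/2}\lesssim\sum_{l\ge l_0}\gamma_l\log M_{l+1}\,\|f\|_2.$$
\end{lemma}

\begin{proof}
Let $\mathcal T_l$ consist of $Q$ and those subcubes of $Q$ in $\mathcal Q$ that belong to $\mathcal E_l$ or have their parent in $\mathcal E_l$. This family is $3M_l$-Carleson. Let $\pi_lR$ be the smallest cube of $\mathcal T_l$ containing $R$. Observe that
\begin{equation}\label{obs}
R\notin\mathcal E_l,\quad R\subset P\subset\pi_lR\quad\Longrightarrow\quad R\in\mathcal S_l(P).
\end{equation}
If $R$ lies in no $\mathcal E_l$, then $\beta_R=0$, since $R\in\mathcal S_l(R)$ for all $l$. For the other cubes $R\in\mathcal S_{l_0}(Q)$,
$$f_R=f_Q+\sum_{l\ge l_0}(f_{\pi_{l+1}R}-f_{\pi_lR}),$$
and the $l$-th term vanishes when $R\in\mathcal E_l$. The term $f_Q$ contributes at most $\gamma_{l_0}\|f\|_2$.

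Fix $l$, and let $I$ be the least integer with $2^I\ge6M_{l+1}$. The \emph{height} of $P\in\mathcal T_{l+1}$ is the number of $P'\in\mathcal T_{l+1}$ with $P\subset P'\subsetneq\pi_lP$. For $R\notin\mathcal E_l$, let $\pi_lR=P_0\supsetneq\dots\supsetneq P_k=\pi_{l+1}R$ be the successive cubes of $\mathcal T_{l+1}$, so that $P_j$ has height $j$. With $k_i=2^i\lfloor k/2^i\rfloor$,
$$f_{P_k}-f_{P_0}=\sum_{i<I}(f_{P_{k_i}}-f_{P_{k_{i+1}}})+(f_{P_{k_I}}-f_{P_0}).$$
We claim that each of these $I+1$ terms contributes $\lesssim\gamma_l\|f\|_2$, which will finish the proof.

Let $i<I$. The $i$-th term is either zero or $f_P-f_{P^*}$, where the height of $P=P_{k_i}$ is an odd multiple of $2^i$ and $P^*$ lies $2^i$ steps above $P$ in $\mathcal T_{l+1}$. By \eqref{obs} and the hypothesis, its squared contribution is at most $\gamma_l^2\sum_P|f_P-f_{P^*}|^2|P|$. The cubes $P$ with a given $P^*$ are disjoint, and on each of them $f_P-f_{P^*}=\sum_{P\subsetneq R'\subset P^*}\mathbb D_{R'}f$. Different cubes $P^*$ involve disjoint sets of cubes $R'$. By orthogonality, $\sum_P|f_P-f_{P^*}|^2|P|\le\|f\|_2^2$.

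For the last term, fix $P_0\in\mathcal T_l$ and consider the cubes $P\in\mathcal T_{l+1}$ with $\pi_lP=P_0$ whose height is divisible by $2^I$. Those of the next such height inside a given $P$ cover at most $3M_{l+1}2^{-I}|P|\le|P|/2$. So these cubes form a $2$-Carleson family. Moreover, $f_P-f_{P_0}$ is the mean on $P$ of
\begin{equation}\label{fP}
f^{P_0}=\sum_{R'\in\mathcal Q:\ \pi_lR'=P_0}\mathbb D_{R'}f.
\end{equation}
Hence the squared contribution is at most $8\gamma_l^2\sum_{P_0}\|f^{P_0}\|_2^2\le8\gamma_l^2\|f\|_2^2$.
\end{proof}

\subsection{Stopping cubes.}
Assume \eqref{jump} and fix $l$. We build a family $\mathcal F_l\subset\mathcal Q$ from the bottom up. All bottom cubes belong to it. For any other $Q$, let $\sigma_l(Q)$ be the partition of $Q$ into the maximal cubes of $\mathcal F_l$ strictly inside $Q$. We put $Q$ in $\mathcal F_l$ exactly when $\mathfrak d(Q,\sigma_l(Q))>4\eps_l$.

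\begin{lemma}\label{lem:pack}
The family $\mathcal F_l$ is $(2m_l+1)$-Carleson.
\end{lemma}

\begin{proof}
Write $m=m_l$ and fix $Q'\in\mathcal Q$. Let $\mathcal P$ be a finite family of dyadic subcubes of $Q'$ that covers each point at most $m$ times. Then
$$\sum_{P\in\mathcal P}\delta(P,\ch P)^2|P|\le m\eps_l^2|Q'|.$$
To see this, split $\mathcal P$ into its generations with respect to inclusion. Complete the $i$-th generation to a partition $\sigma_i$ by cubes of one very small size, and obtain $\tau_i$ by replacing the cubes of that generation with their children. Now use the definition of $\nu_m$. Applying the bound to each family $\bigcup_{P\in\mathcal P}\ch^sP$ and using Minkowski's inequality, we get
\begin{equation}\label{rhosum}
\sum_{P\in\mathcal P}\rho(P)^2|P|\le4m\eps_l^2|Q'|.
\end{equation}

Let $\mathcal G_1,\mathcal G_2,\dots$ be the generations of the non-bottom cubes of $\mathcal F_l$ inside $Q'$, and let $G_i$ be the union of $\mathcal G_i$. Complete $\mathcal G_i$ by bottom cubes to a partition $\sigma_i$ of $Q'$. On each $Q\in\mathcal G_i$, the partition $\sigma_{i+1}$ coincides with $\sigma_l(Q)$. Use the definition of $\nu_m$ with $\tau_i=\sigma_{i+1}$, and use \eqref{rhosum} for the cubes of all $\sigma_l(Q)$ with $Q\in\mathcal G_1\cup\dots\cup\mathcal G_m$. This gives
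$$16\eps_l^2m|G_m|\le\sum_{i\le m}\sum_{Q\in\mathcal G_i}\mathfrak d(Q,\sigma_l(Q))^2|Q|\le5m\eps_l^2|Q'|.$$
Thus $|G_m|\le|Q'|/2$. By iteration, $|G_{pm+1}|\le2^{-p}|Q'|$, and so $\sum_i|G_i|\le2m|Q'|$. The bottom cubes add $|Q'|$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:carl}.}
Let $l_0$ be chosen below, and put $\mathcal E_l=\mathcal F_{l_0}\cup\dots\cup\mathcal F_l$. By Lemma \ref{lem:pack}, this family is $6m_l$-Carleson. Let $\mathsf C$ be the best constant in
$$\sum_{R\in\mathcal S_{l_0}(Q)}\|\beta_Rf_R\|^2\le\mathsf C^2\|f\|^2_{L_2(Q)},\qquad Q\in\mathcal Q,\ f\in L_2(Q;V).$$
It is finite because $\mathcal Q$ is finite.

If $Q\in\mathcal E_l$, then $\mathcal S_l(Q)$ is empty. Otherwise $\mathfrak d(Q,\sigma_l(Q))\le4\eps_l$ and
$$\mathcal S_l(Q)\subset\mathcal S(Q,\sigma_l(Q))\cap\mathcal S_{l_0}(Q).$$
Write $\beta_Rw=\beta_R(w+g_R)-\beta_Rg_R$, with $g$ as in Lemma \ref{lem:test}. We obtain
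$$\Big(\sum_{R\in\mathcal S_l(Q)}\|\beta_Rw\|^2\Big)^{1/2}\lesssim(1+\mathsf C)\,\eps_l|Q|^{1/2}|w|.$$
Since $\log(6m_{l+1})\lesssim2^l$, Lemma \ref{lem:rm} yields
$$\mathsf C\le C_1(1+\mathsf C)\sum_{l\ge l_0}2^l\eps_l,\qquad C_1=C_1(n,\lambda,\Lambda).$$
Choose $l_0$ so that $C_1\sum_{l\ge l_0}2^l\eps_l\le\frac12$. Then $\mathsf C\le1$.

Finally, use the notation of Lemma \ref{lem:rm} and \eqref{fP} with $Q=Q_0$ and $l=l_0$. If $R\notin\mathcal E_{l_0}$ and $P=\pi_{l_0}R$, then $R\in\mathcal S_{l_0}(P)$ and $f_R=(f_P1_P+f^P)_R$. For $R\in\mathcal E_{l_0}$ we use $\|\beta_R\|^2\lesssim|R|$. Altogether,
$$\sum_{R\in\mathcal Q}\|\beta_Rf_R\|^2\lesssim\sum_{P\in\mathcal T_{l_0}}\big(|f_P|^2|P|+\|f^P\|_2^2\big)\lesssim m_{l_0}\|f\|^2_{L_2(Q_0)}.$$
As $l_0$ does not depend on $Q_0$ or $J$, the proposition follows. \qed

\section{Perturbed Dirac operators: proof of Theorem \ref{thm:dirac}}

We first show that \eqref{ent} implies \eqref{jump}. Then we pass from the dyadic estimate to \eqref{quad}. In the next two lemmas the constants depend only on $n$, and $\vartheta=1/(n+2)$.

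\subsection{Jumps of projections and of their products.}

\begin{lemma}\label{lem:cz}
Let $1<q\le4/3$, with conjugate exponent $q'$, and let $\sigma_0\preceq\dots\preceq\sigma_m$ be partitions of $Q_0$. Then $\|\Gamma_{\sigma_0}f\|_q\le Cq'\|f\|_q$ and
$$\Big(\frac1m\sum_{i=1}^m\|(\Gamma_{\sigma_i}-\Gamma_{\sigma_{i-1}})f\|_q^q\Big)^{1/q}\le Cq'm^{-\vartheta}\|f\|_q,\qquad f\in L_q(Q_0;V).$$
\end{lemma}

\begin{proof}
On the first component, $\Gamma_Q$ subtracts the mean. On the second, it has the kernel $\nabla_x\nabla_yG_Q(x,y)$ off the diagonal, where $G_Q$ is the Dirichlet Green function. For $Q=[0,1]^n$, odd reflection gives
$$G_Q(x,y)=\sum_{\epsilon\in\{\pm1\}^n}\epsilon_1\cdots\epsilon_n\,G(x_1-\epsilon_1y_1,\dots,x_n-\epsilon_ny_n),$$
where $G$ is the Green function of $\R^n/2\mathbb Z^n$. Each argument of $G$ is at distance at least $|x-y|$ from $2\mathbb Z^n$. Hence $|\nabla_x\nabla_y^2G_Q(x,y)|\lesssim|x-y|^{-n-1}$, and by scaling this holds for all cubes. Consequently, if $b$ has mean zero and is supported in a dyadic cube $R\subset Q_0$ with center $x_R$, then
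\begin{equation}\label{ker}
|\Gamma_\sigma b(x)|\lesssim\ell(R)|x-x_R|^{-n-1}\|b\|_1\qquad(x\notin3R)
\end{equation}
for every partition $\sigma$. Indeed, either $R$ lies in a cube of $\sigma$ and the kernel bound applies, or $\Gamma_\sigma b$ is supported in $R$.

Let $Tf=m^{-1/2}((\Gamma_{\sigma_i}-\Gamma_{\sigma_{i-1}})f)_{i\le m}$, with values in $\ell_2^m(V)$. By orthogonality, $T$ has norm at most $m^{-1/2}$ on $L_2$. It also satisfies \eqref{ker}. Put $s=3m^\vartheta$. Given $t>0$, make the dyadic Calder\'on-Zygmund decomposition of $f$ at height $s^{n+1}t$, and remove the $s$-fold dilates of the selected cubes. (If the mean of $|f|$ exceeds this height, the next bound is trivial.) The good part, the removed set and the bad part give, in this order,
$$t\,|\{|Tf|>t\}|\lesssim\Big(\frac{s^{n+1}}m+\frac1s+\frac1s\Big)\|f\|_1\lesssim m^{-\vartheta}\|f\|_1.$$
Marcinkiewicz interpolation gives $\|Tf\|_q\le Cq'm^{-\vartheta}\|f\|_q$. This implies the second assertion because $q\le2$. The first is proved in the same way.
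\end{proof}

\begin{lemma}\label{lem:mono}
Let $K_1,\dots,K_k:\R^n\to\mathcal B(V)$ be strongly measurable and bounded by one, and let $r\ge1$ be an integer. Suppose that each $K_i$ either takes at most $2^r$ values or has rank at most $r$ at every point. Then the family $\Psi^Qw=\Gamma_QK_k\cdots\Gamma_QK_1(w1_Q)$ satisfies
$$\nu_m(\Psi)\le(Ckr)^{2k}m^{-c/k}.$$
\end{lemma}

\begin{proof}
Fix partitions $\sigma_1\preceq\tau_1\preceq\dots\preceq\tau_m$ of $Q_0$. Normalize the measure of $Q_0$, and take $q'=kr+4$. Let $\Psi_i^\sigma$ be the product formed with $K_1,\dots,K_i$.

\smallskip
\noindent\textbf{Choice of spaces.} We represent $\Psi^\sigma_i$ by an element $f_i^\sigma$ of a Banach space $X_i$, with
$$f_0^\sigma=1\in X_0=L_q(Q_0),\qquad f_i^\sigma=G_i^\sigma M_if_{i-1}^\sigma,$$
where $M_i$ does not depend on $\sigma$.

Write $\Gamma_\sigma=\sum_{\mu,\nu=0}^n\Gamma_\sigma^{\mu\nu}e_{\mu\nu}$, with scalar operators $\Gamma_\sigma^{\mu\nu}$ and matrix units $e_{\mu\nu}\in\mathcal B(V)$. As long as the factors are of the first kind, say $K_i=\sum_a1_{E_{i,a}}K_{i,a}$ with disjoint sets $E_{i,a}$, we expand
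$$\Psi_i^\sigma(x)=\sum_{\omega\in W_i}f^\sigma_{i,\omega}(x)T_\omega.$$
Here $W_0$ has one element, with $T_\omega=I$, and recursively
$$T_{(\mu,\nu,a,\omega)}=e_{\mu\nu}K_{i,a}T_\omega,\qquad f^\sigma_{i,(\mu,\nu,a,\omega)}=\Gamma_\sigma^{\mu\nu}(1_{E_{i,a}}f^\sigma_{i-1,\omega}).$$
Take $X_i=L_q(Q_0;\ell_q(W_i))$. Let $M_i$ multiply by the indicators, and let $G_i^\sigma$ apply the operators $\Gamma^{\mu\nu}_\sigma$. Disjointness gives $\|M_i\|\le(n+1)^2$. The $T_\omega$ are contractions and $|W_i|\le(n+1)^{2k}2^{kr}$. Therefore
\begin{equation}\label{words}
\Big\|\sum_\omega z_\omega T_\omega\Big\|\le|W_i|^{1/q'}\|z\|_{\ell_q}\le C\|z\|_{\ell_q}.
\end{equation}

From the first factor of the second kind onwards, take $X_i=L_q(Q_0;S_2(V))$, $f_i^\sigma=\Psi_i^\sigma$ and $G_i^\sigma=\Gamma_\sigma$. At that first index, $M_if=K_i\sum_\omega f_\omega T_\omega$ has norm at most $C\sqrt r$, by \eqref{words}. At later indices, $M_i$ is left multiplication by $K_i$, a contraction.

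In every case, $G_i^\sigma$ satisfies both estimates of Lemma \ref{lem:cz} on $X_i$. For $\ell_q(W_i)$ we add the $q$-th powers of scalar estimates. For $S_2(V)$ we apply the lemma with a larger Hilbert space. Choose $b\le Ckr^{3/2}$ that dominates $1$ and all the numbers $Cq'\|M_i\|$, where $Cq'$ is the constant of Lemma \ref{lem:cz}. Then $\|f_i^\sigma\|\le b^i$.

\smallskip
\noindent\textbf{Counting the jumps.} Let $0<\eps\le1$. We claim that the list $\sigma_1,\tau_1,\dots,\tau_m$ can be cut into at most $(2\eps^{-1/\vartheta})^i$ intervals, on each of which $f_i^\sigma$ stays within $i\eps b^i$ of a fixed vector of norm at most $b^i$.

This is clear for $i=0$. Consider an interval for $i-1$, with fixed vector $g$. Go through it, and start a new subinterval whenever
$$\|(G_i^\sigma-G_i^{\sigma_*})M_ig\|>\eps b^i,$$
where $\sigma_*$ is the first element of the current subinterval. If this happens $p\ge1$ times, Lemma \ref{lem:cz} gives $\eps b^i\le p^{-\vartheta}b^i$. So there are at most $2\eps^{-1/\vartheta}$ subintervals. On each of them,
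$$\|f_i^\sigma-G_i^{\sigma_*}M_ig\|\le(i-1)\eps b^i+\eps b^i.$$
This proves the claim.

Take $\eps=m^{-\vartheta/(2k)}$. For $i=k$, at most $2^km^{1/2}$ of the pairs $(\sigma_j,\tau_j)$ are separated by a cut. With \eqref{words}, it follows that
\begin{equation}\label{l1}
\frac1m\sum_{j=1}^m\int_{Q_0}\|\Psi^{\sigma_j}(x)-\Psi^{\tau_j}(x)\|\lesssim b^k(k\eps+2^km^{-1/2})\le(Cb)^km^{-\vartheta/(2k)}.
\end{equation}
By Lemma \ref{lem:cz} and duality, $\|\Gamma_\sigma\|_{L_4\to L_4}\le C$. For $Q\in\sigma_j$ and $|w|=1$, apply $\|\cdot\|_2\le\|\cdot\|_1^{1/3}\|\cdot\|_4^{2/3}$ to $(\Psi^Q-\Psi^{\tau_j})w$, with normalized measure on $Q$. This gives
$$\delta_\Psi(Q,\tau_j)\le C^k\Big(\frac1{|Q|}\int_Q\|\Psi^{\sigma_j}(x)-\Psi^{\tau_j}(x)\|\Big)^{1/3}.$$
Jensen's inequality and \eqref{l1} finish the proof, with $c=\vartheta/6$.
\end{proof}

\subsection{Jumps of the correctors.}

\begin{proposition}\label{prop:jump}
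If $B$ satisfies \eqref{ell} and \eqref{ent}, then \eqref{jump} holds in every dyadic system, with $(\eps_l)$ depending only on $n,\lambda,\Lambda$ and $r$.
\end{proposition}

\begin{proof}
Replace $B$ by $\lambda\Lambda^{-2}B$. This changes neither $\Phi$ nor the validity of \eqref{ent}. Now $\|B(x)\|\le1$. If $\Gamma$ is the orthogonal projection onto $\mathcal R$ and $K=I-B$, then
$$\|\Gamma K\Gamma\|\le\kappa:=(1-\lambda^2/\Lambda^2)^{1/2}<1.$$
Since $\Gamma_Q$ annihilates constants, the equation for the corrector has the solution
\begin{equation}\label{neumann}
\Phi^Qw=w1_Q+\sum_{k\ge1}(\Gamma_QK)^k(w1_Q).
\end{equation}

Fix $\eps_*>0$ with $\kappa+4\eps_*<1$. For $j\ge0$, put $t_j=2^{-j}\eps_*$ and $r_j=4r(t_j/2)$. Then $\sum_j2^{-j}\log r_j<\infty$. Take a set $\mathcal N$ for the accuracy $t_j/2$, and replace each of its elements by a value of $B$ that it approximates, if there is one. This at most doubles the rank and the error. We obtain a measurable function $N_j$, bounded by one and with at most $2^{r_j/2}$ values, such that $s_{r_j/2+1}(B-N_j)\le t_j$. Put
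$$F_j=(B-N_j)\,\varphi_j(|B-N_j|),\qquad\varphi_j(s)=(1-t_j/s)_+.$$
Then $F_j$ is strongly measurable, is bounded by $2$, and has rank at most $r_j/2$. Moreover, $B_j=N_j+F_j$ satisfies $\|B-B_j\|\le t_j$.

Write $K=\sum_{j\ge0}K_j$, with $K_0=I-B_0$ and $K_j=B_{j-1}-B_j$ for $j\geq1$. Each $K_j$ is the sum of two functions bounded by $4$. One takes at most $2^{r_j}$ values, and the other has rank at most $r_j$. Also $\|\Gamma K_j\Gamma\|\le a_j$ and $\|K_j\|\lesssim a_j$, where
$$a_0=\kappa+\eps_*,\qquad a_j=3t_j\quad(j\ge1),\qquad a:=\sum_ja_j<1.$$

For $\mathbf j=(j_1,\dots,j_k)$, let $\Psi_{\mathbf j}^Qw=\Gamma_QK_{j_k}\cdots\Gamma_QK_{j_1}(w1_Q)$ and $a_{\mathbf j}=\prod_ia_{j_i}$. Since $\Gamma_Q\le\Gamma$, we have $\|\Psi_{\mathbf j}^Q\|\lesssim a_{\mathbf j}|Q|^{1/2}$. Splitting $\Psi_{\mathbf j}$ into $2^k$ products, we can also apply Lemma \ref{lem:mono}. Thus
$$\nu_m(\Psi_{\mathbf j})\le\min\big(Ca_{\mathbf j},\,E_{\mathbf j}m^{-c/k}\big),\qquad E_{\mathbf j}=\big(Ck\max_ir_{j_i}\big)^{2k}.$$
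By \eqref{neumann} and the triangle inequality,
$$\nu_{m_l}(\Phi)\le\eps_l:=\sum_{\mathbf j}\min\big(Ca_{\mathbf j},\,E_{\mathbf j}m_l^{-c/k}\big).$$
For $0<u\le E$ and $0<\gamma\le1$ we have
$$\sum_l2^l\min(u,Em_l^{-\gamma})\lesssim u\gamma^{-1}\log(2E/u),$$
as one sees by splitting the sum at $2^l=2\gamma^{-1}\log_2(2E/u)$. Therefore
\begin{align*}
\sum_l2^l\eps_l&\lesssim\sum_{k\ge1}k^3\sum_{j_1,\dots,j_k}a_{\mathbf j}\sum_{i=1}^k(1+j_i+\log r_{j_i})\\
&=\sum_{k\ge1}k^4a^{k-1}\sum_{j\ge0}a_j(1+j+\log r_j)<\infty.\qedhere
\end{align*}
\end{proof}

\subsection{Proof of Theorem \ref{thm:dirac}.}
We use two abstract facts from \cite[Propositions 1.2 and 3.1]{AAM10}. They hold on any Hilbert space, for $D$ self-adjoint and $B$ bounded and strictly accretive on the range of $D$.
\begin{itemize}
\item The operator $BD$ is bisectorial, and the space is the topological direct sum of $\ker D$ and $B\mathcal R$. In particular, $(1+t^2(BD)^2)^{-1}$ and $\Theta_t=tBD(1+t^2(BD)^2)^{-1}$ are bounded uniformly in $t$.
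\item If \eqref{quad} holds for $B$ and for $B^*$, then $BD$ has a bounded holomorphic functional calculus and $\operatorname{sgn}(BD)$ is invertible on $B\mathcal R$. This gives the assertion about $\sqrt{(BD)^2}$.
\end{itemize}
Our hypotheses are invariant under $B\mapsto B^*$. So it suffices to prove \eqref{quad} for $f=BDu$ with $u\in\mathcal R\cap\dom D$. Such a function $u$ belongs to $W^{1,2}$, and $\|\nabla u\|_2=\|Du\|_2$.

Consider the $3^n$ dyadic systems
$$\{2^{-j}([0,1)^n+k+(-1)^j\omega):\ j\in\mathbb Z,\ k\in\mathbb Z^n\},\qquad\omega\in\{0,\tfrac13,\tfrac23\}^n.$$
Let $\mathcal C_j$ be the set of all their cubes of side $2^{-j}$, and put
$$e_R=\|\beta_R(Du)_R\|+\Omega_R(u),\qquad e_j^2=\sum_{R\in\mathcal C_j}e_R^2.$$
By Propositions \ref{prop:carl} and \ref{prop:jump} and by \eqref{dor},
\begin{equation}\label{ej}
\sum_{j\in\mathbb Z}e_j^2\lesssim\|Du\|_2^2.
\end{equation}

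\noindent\textbf{Gluing the local solutions.} Fix $j$. Since $DA_Ru=(Du)_R$, for each $R\in\mathcal C_j$ there is $v_R\in\mathcal H_R$ with $\|u-v_R\|_{L_2(R)}\le2^{-j}e_R$. The middle thirds of these cubes tile $\R^n$. So there is a smooth partition of unity $(\eta_R)$, with $\eta_R$ supported in $\frac12R$ and $|\nabla\eta_R|\lesssim2^j$. Put $u_j=\sum_R\eta_Rv_R$. By \eqref{cacc}, $u_j\in\dom D$. Clearly
\begin{equation}\label{g1}
\|u-u_j\|_2\lesssim2^{-j}e_j.
\end{equation}

On $\frac12R'$ we have $u_j-v_{R'}=\sum_R\eta_R(v_R-v_{R'})$. Here $v_R-v_{R'}$ is a solution in the interior of $R\cap R'$, with $L_2$-norm at most $2^{-j}(e_R+e_{R'})$ there. Apply \eqref{cacc} with the product of $\eta_R$ and a cutoff that equals one near $\frac12R'$ and is supported inside $R'$. We obtain
$$\|D(u_j-v_{R'})\|_{L_2(\frac12R')}\lesssim\sum_{R\in\mathcal C_j:\ R\cap R'\ne\emptyset}e_R.$$
For $\varphi\in\dom D$ we have $\langle BDv_{R'},D(\eta_{R'}\varphi)\rangle=0$. Hence
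\begin{equation}\label{g2}
|\langle BDu_j,D\varphi\rangle|=\Big|\sum_{R'}\langle BD(u_j-v_{R'}),D(\eta_{R'}\varphi)\rangle\Big|\lesssim e_j\big(\|D\varphi\|_2+2^j\|\varphi\|_2\big).
\end{equation}

\noindent\textbf{Estimate of $\Theta_tBDu$.} Let $2^{-j-1}<t\le2^{-j}$. On $\dom D$ we have
$$\Theta_tBD=t^{-1}\big(1-(1+t^2(BD)^2)^{-1}\big).$$
So \eqref{g1} gives $\|\Theta_tBD(u-u_j)\|_2\lesssim e_j$. For $g\in L_2$, write $\Theta_t^*g=D\varphi$ with $\varphi=tB^*(1+t^2(DB^*)^2)^{-1}g$. Then $\|D\varphi\|_2+2^j\|\varphi\|_2\lesssim\|g\|_2$, and \eqref{g2} gives $\|\Theta_tBDu_j\|_2\lesssim e_j$. Thus $\|\Theta_tBDu\|_2\lesssim e_j$. Now \eqref{quad} follows from \eqref{ej}, since $\|Du\|_2\lesssim\|BDu\|_2$. \qed

\section{Optimality: proof of Theorem \ref{thm:sharp}}

As in McIntosh's example \cite{Mc72}, the obstruction is triangular truncation along lacunary frequencies. We put it in a form that also serves in Section 5.

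Let $\sP=(\sP_1,\dots,\sP_n)$ be strongly commuting self-adjoint operators on a Hilbert space. Let $\mathcal W$ be their common domain, with $\|u\|_{\mathcal W}=\|u\|+\|\sP u\|$. For an operator $b$ with $\|b\|<1$, define $L(b)=|\sP|^2+\sP_1b\sP_1$ by its form on $\mathcal W$. Put
$$S(b)u(t)=t^{-1}\big(u-(1+t^2L(b))^{-1}u\big),\qquad C(b)=\sup_{\|u\|_{\mathcal W}\le1}\|S(b)u\|,$$
where functions of $t>0$ are measured in $L_2(dt/t)$. McIntosh's quadratic estimate for maximal accretive operators \cite{Mc86} states that $\|S(b)u\|\simeq\|\sqrt{L(b)}\,u\|$, and that the left side is finite exactly on $\dom\sqrt{L(b)}$. By the closed graph theorem, $\mathcal W\subset\dom\sqrt{L(b)}$ if and only if $C(b)<\infty$.

For fixed $t$, the vector $S(b)u(t)$ is holomorphic in $b$. Its derivative at the origin is the paraproduct
$$\Pi(b)u(t)=t\sP_1J_t\,b\,\sP_1J_tu,\qquad J_t=(1+t^2|\sP|^2)^{-1}.$$

\subsection{A lower bound for the paraproduct.}
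Given $m\ge4$ and numbers $\mu_p\in[0,1]$ for $1\le p\le m/4$, consider the matrix
\begin{equation}\label{h}
h_{jk}=\frac1m\sum_p\mu_pe^{2\pi ip(j-k)/m},\qquad1\le j,k\le m.
\end{equation}
It is Hermitian, and its nonzero eigenvalues are the nonzero $\mu_p$. Put $\xi_j=(m^{3j},0,\dots,0)$.

\begin{lemma}\label{lem:lower}
Let $(y_j)_{j\le m}$ be orthonormal, and let $(y_j')_{j\le m}$ be orthogonal with common norm $c_0\in[\frac12,1]$. Suppose that
$$\|b\|\le1,\qquad by_k=\sum_jh_{jk}y_j',\qquad\|(\sP-\xi_j)y_j\|,\ \|(\sP-\xi_j)y'_j\|\le m^{3/2}.$$
Then $u=\sum_km^{-3k}y_k$ satisfies $\|u\|_{\mathcal W}\lesssim\sqrt m$ and
$$\|\Pi(b)u\|\ge c\sqrt m\sum_p\frac{\mu_p}p-C.$$
\end{lemma}

\begin{proof}
The bound for $\|u\|_{\mathcal W}$ is immediate. For a Lipschitz function $F$, the spectral theorem gives $\|F(\sP)y-F(\xi)y\|\le\operatorname{Lip}(F)\|(\sP-\xi)y\|$. The symbol of $\sP_1J_t$ is Lipschitz uniformly in $t$. So, for $t=sm^{-3j}$ with $1\le s\le2$,
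$$\sP_1J_tu=\sum_{k<j}y_k+\frac{y_j}{1+s^2}+O(m^{-1/2}),\qquad t\sP_1J_ty_j'=\frac{s}{1+s^2}\,y_j'+O(m^{-3/2}).$$
Consequently
$$\langle\Pi(b)u(t),y_j'\rangle=\frac{c_0^2s}{1+s^2}\Big(\sum_{k<j}h_{jk}+\frac{h_{jj}}{1+s^2}\Big)+O(m^{-1/2}).$$
Take imaginary parts, integrate over these $m$ disjoint intervals of $t$, and use the Cauchy-Schwarz inequality. We get
$$\|\Pi(b)u\|\ge cm^{-1/2}\Big|\operatorname{Im}\sum_{j>k}h_{jk}\Big|-C.$$
If $z^m=1$ and $z\ne1$, then $\sum_{j>k}z^{j-k}=mz/(1-z)$. Hence
$$\operatorname{Im}\sum_{j>k}h_{jk}=\frac12\sum_p\mu_p\cot\frac{\pi p}m\gtrsim m\sum_p\frac{\mu_p}p.\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}.}
Put $s_j=\sup\{\eps:r(\eps)\ge j\}$. The sequence $(s_j)$ decreases to zero, and at most $r(\eps)$ of its terms exceed $\eps$. Moreover,
$$\sum_j\frac{s_j}j=\int_0^1\sum_{j\le r(\eps)}\frac1j\,d\eps=\infty.$$
Split the positive integers into consecutive blocks $(n_i,n_{i+1}]$, of lengths tending to infinity, over which the sums of $s_j/j$ tend to infinity.

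For the $i$-th block, take $m=4(n_{i+1}-n_i)$ and $\mu_p=s_{n_i+p}$ in \eqref{h}. Then $\sum_p\mu_p/p\to\infty$ as $i\to\infty$. On $L_2(\R^n;\mathbb C^m)$, let $\sP=-\mathrm i\nabla$ and
$$b_i(x)=\big(h_{jk}e^{\mathrm i(\xi_j-\xi_k)\cdot x}\big)_{j,k\le m},\qquad y_j=y_j'=e^{\mathrm i\xi_j\cdot x}\chi(x)e_j,$$
where $\chi\in C_c^\infty$ is fixed and $\|\chi\|_2=1$. Lemma \ref{lem:lower} applies for large $i$. It shows that the norm of $\Pi(b_i)$ on $\mathcal W$ tends to infinity. By Cauchy's formula, there are $z_i$ with $|z_i|=\frac12$ and $C(z_ib_i)\to\infty$.

Let $b=\bigoplus_iz_ib_i$, and let $A=\operatorname{diag}(1+b,1,\dots,1)$. Then $C(b)=\infty$, so $W^{1,2}\not\subset\dom\sqrt{L_A}$. Since $b_i(x)$ is unitarily equivalent to $h$, the nonzero singular values of $A(x)-I$ are the numbers $s_j/2$. Thus $\mathfrak c(A,\eps)\le r(\eps)$, with $\mathcal N=\{I\}$. Finally, $A$ is continuous because $\|b_i\|_\infty\to0$. \qed

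\section{Quantum tori: proof of Theorem \ref{thm:torus}}

\subsection{Proof of part (i).}
We use transference along the torus action, as in \cite{CXY13}. Let $H=L_2(\mathbb T^n_\theta)$, and let $A(x)=e^{ix\cdot\sP}ae^{-ix\cdot\sP}$, which is left multiplication by $\varsigma_x(a)$. If $\|a\|_{(\alpha)}<\infty$, periodicity shows that the range of $A$ is covered by $O(t^{-n})$ balls of radius $\|a\|_{(\alpha)}(\log\log(e^e/t))^{-\alpha}$ for each $t\le1$. Hence $\log\mathfrak c(A,\eps)\lesssim\eps^{-1/\alpha}$, which is integrable for $\alpha>1$. So Corollary \ref{cor:kato} applies to $A$ under either hypothesis.

Conjugation by the unitary $g(x)\mapsto e^{ix\cdot\sP}g(x)$, followed by the Fourier transform, turns $L_A$ into the direct integral of the operators $L_{a,\xi}=(\sP+\xi)^*a(\sP+\xi)$. Let $u\in W^{1,2}(\mathbb T^n_\theta)$ and $\chi\in C_c(\R^n)$. The square function estimate for $L_A$, applied to $\chi(\xi)u$, reads
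$$\int|\chi(\xi)|^2\int_0^\infty\|u-(1+t^2L_{a,\xi})^{-1}u\|_2^2\,\frac{dt}{t^3}\,d\xi\lesssim\int|\chi(\xi)|^2\|(\sP+\xi)u\|_2^2\,d\xi.$$
The resolvents are continuous in $\xi$. Let $|\chi|^2$ concentrate at the origin. Fatou's lemma and \cite{Mc86} then give $\|\sqrt{L_a}\,u\|_2\lesssim\|\sP u\|_2$. The same holds for $a^*$. For $u\in\dom L_a$ we deduce
$$\lambda\|\sP u\|_2^2\le|\langle\sqrt{L_a}\,u,\sqrt{L_{a^*}}\,u\rangle|\lesssim\|\sqrt{L_a}\,u\|_2\|\sP u\|_2.$$
Since $\dom L_a$ is a core for $\sqrt{L_a}$, this proves (i). For $\alpha>1$, the constants depend only on $n,\lambda,\alpha$ and an upper bound for $\|a\|_{(\alpha)}$. \qed

\subsection{Proof of part (ii).}
We take $a=\operatorname{diag}(1+b,1)$ with $b\in\mathcal A_\theta$, so that $L_a=L(b)$ in the notation of Section 4. The building blocks come from orbit towers, which are also used in \cite{CH26}.

\smallskip
\noindent\textbf{The building blocks.} Let $m$ be a large denominator of the continued fraction of $\theta$. Then the points $j\theta$, $1\le j\le m$, are $1/(2m)$-separated in $\R/\mathbb Z$. Identify functions on $\R/\mathbb Z$ with functions of the generator $U_1$. Rescaling a fixed bump function, choose a smooth $f$ supported in an arc of length less than $1/(2m)$, with
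$$0\le f\le1,\qquad\|f^3\|_2\ge\tfrac12\|f\|_2,\qquad\|f'\|_\infty\lesssim m,\qquad\|f'\|_2\lesssim m\|f\|_2.$$
The translates $f_j=U_2^jfU_2^{-j}$, $1\le j\le m$, have disjoint supports. Hence the elements $v_j=U_1^{m^{3j}}f_jU_2^j$ satisfy $v_j^*v_k=\delta_{jk}f^2$. With $\mu_p=1$ in \eqref{h}, put
$$b_m=\sum_{j,k}h_{jk}v_jv_k^*,\qquad y_j=\frac{v_j}{\|f\|_2},\qquad y_j'=\frac{v_jf^2}{\|f\|_2}.$$
The row $(v_j)$ is a contraction, so $\|b_m\|\le1$. Also $b_my_k=\sum_jh_{jk}y_j'$. The vectors $(\sP-\xi_j)y_j$ and $(\sP-\xi_j)y'_j$ have norm $O(m)$. By Lemma \ref{lem:lower}, there are $u_m$ with
\begin{equation}\label{low}
\|u_m\|_{\mathcal W}\le1,\qquad\|\Pi(b_m)u_m\|\gtrsim\log m.
\end{equation}
On the other hand, $\|\varsigma_x(b_m)-b_m\|\lesssim\min(1,m^{3m+2}|x|)$. Thus
\begin{equation}\label{bm}
\|b_m\|_{(\gamma)}\le C_\gamma(\log m)^\gamma\qquad\text{for every }\gamma>0.
\end{equation}

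\noindent\textbf{The contradiction.} Let $Z$ be the closure of the smooth elements for $\|\cdot\|_{(\alpha)}$. Suppose that $C(b)<\infty$ for all $b\in Z$ with $\|b\|_{(\alpha)}<\frac14$. By Fatou's lemma, $C(b)$ is lower semicontinuous. By Baire's theorem, there are a smooth $b_*$ with $\|b_*\|_{(\alpha)}<\frac14$ and a number $0<\rho<\frac14$ such that $C(b)$ is bounded for $b\in Z$ with $\|b-b_*\|_{(\alpha)}\le2\rho$. For $|\zeta|\le\frac32$, define
$$F_m(\zeta)=\frac{\partial}{\partial z}S(\zeta b_*+zb_m)u_m\Big|_{z=0}.$$

Fix $\gamma>1$. By \eqref{bm} and the uniformity in part (i), $C(\zeta b_*+zb_m)$ is bounded independently of $m$ for $|\zeta|\le\frac32$ and $|z|\le\frac18(\log m)^{-\gamma}$. By the choice of $b_*$, it is also bounded for $|\zeta-1|\le\rho$ and $|z|\le\rho C_\alpha^{-1}(\log m)^{-\alpha}$. Cauchy's estimate gives
$$\|F_m(\zeta)\|\lesssim_\gamma(\log m)^\gamma\quad(|\zeta|\le\tfrac32),\qquad\|F_m(\zeta)\|\lesssim(\log m)^\alpha\quad(|\zeta-1|\le\rho).$$
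Being bounded and holomorphic for each $t$, the function $F_m$ is holomorphic with values in $L_2(dt/t)$. Let $\omega>0$ be the harmonic measure, seen from $0$, of the circle $|\zeta-1|=\rho$ in the domain $\{|\zeta|<\frac32,\ |\zeta-1|>\rho\}$. It depends on neither $\gamma$ nor $m$. Since $F_m(0)=\Pi(b_m)u_m$, the two constants theorem and \eqref{low} yield
$$\log m\lesssim_\gamma(\log m)^{\gamma(1-\omega)+\alpha\omega}$$
for infinitely many $m$. As $\alpha<1$, this is false when $\gamma$ is close to one. \qed

\begin{remark}
\emph{(i). For the element $a$ of part (ii), the function $A(x)=\varsigma_x(a)$ on $\R^2$ has compact range with $\log\log N(\eps)\lesssim\eps^{-1/\alpha}$. By the transference above, it violates \eqref{kato}. So, for covering numbers alone, the growth $\log\log N(\eps)\lesssim\eps^{-\gamma}$ is sufficient when $\gamma<1$ and insufficient when $\gamma>1$. We do not decide the case $\gamma=1$, nor the case $\alpha=1$ of Theorem \ref{thm:torus}.}

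\emph{(ii). Theorem \ref{thm:sharp} shows that \eqref{ent} is the best possible bound on the complexity. It is not necessary for an individual coefficient, since self-adjoint elliptic coefficients always satisfy \eqref{kato}.}
\end{remark}

\end{document}
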